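\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}{Lemma}[section]
\theoremstyle{definition}
\newtheorem{remark}{Remark}[section]
\newtheorem{example}{Example}[section]
\newcommand{\R}{\mathbb{R}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\eps}{\varepsilon}

\title{Weyl's law for arbitrary H\"ormander operators and the Fefferman--Phong problem for Dirichlet eigenvalues}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We determine the asymptotic behaviour of the eigenvalues of an arbitrary smooth H\"ormander operator $\triangle_X=-\sum_jX_j^*X_j$, on a closed manifold or on a smooth non-characteristic domain with the Dirichlet condition. No equiregularity, homogeneity, analyticity or stratification is assumed. We prove that $\lambda_k=\cN^{-1}(k)(1+O(k^{-\delta}))$ for some $\delta>0$. Here $\cN$ is an explicit integral built from the commutators of the vector fields and a universal kernel on a free nilpotent group. The same law holds on almost every sublevel set of any Lipschitz function. We also show that the Fefferman--Phong estimate for Dirichlet eigenvalues holds on all non-characteristic domains, and on all sublevel sets outside a zero-dimensional set of levels, but can fail on a disc. Finally, we show that for smooth vector fields the growth exponent of $\lambda_k$ can be irrational or fail to exist.
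\end{abstract}

\section{Introduction and main results}

For $n\ge2$, let $M$ be a closed connected $n$-dimensional manifold with a smooth positive density $dx$. Let $X=(X_1,\ldots,X_m)$ be real smooth vector fields on $M$, subject to one assumption:
\begin{enumerate}
\item[(H)] For some integer $s\ge1$, the commutators of $X_1,\ldots,X_m$ of length at most $s$ span $T_xM$ at every $x\in M$.
\end{enumerate}
Put $L=-\triangle_X=\sum_jX_j^*X_j$. For a non-empty open set $\Omega\subset M$, let $H^1_{X,0}(\Omega)$ be the closure of $C_0^\infty(\Omega)$ in the norm $(\|u\|_2^2+\|Xu\|_2^2)^{1/2}$. We consider the problem
\begin{equation}\label{1-1}
-\triangle_Xu=\lambda u\quad\text{on }\Omega,\qquad u\in H^1_{X,0}(\Omega).
\end{equation}
The associated self-adjoint operator $L_\Omega$ has discrete eigenvalues $\lambda_1\le\lambda_2\le\cdots$, with counting function $N(\lambda)=\#\{k\mid\lambda_k\le\lambda\}$. The case $\Omega=M$ is allowed. Bounded open subsets of $\R^n$ are covered as well: place $\overline\Omega$ in a large torus, cut off the $X_j$ away from $\overline\Omega$, and add fields $\chi\partial_{x_i}$ with $\chi=0$ near $\overline\Omega$ so that (H) holds.

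For equiregular vector fields, M\'etivier \cite{Met} extended Weyl's law by proving $\lambda_k\sim ck^{2/\nu}$, where $\nu$ is the homogeneous dimension. Without equiregularity, Fefferman and Phong \cite{FP} proved on closed manifolds that
\begin{equation}\label{FP}
N(\lambda)\approx\int_\Omega\frac{dx}{|B(x,\lambda^{-1/2})|}\qquad\text{as }\lambda\to+\infty,
\end{equation}
where $B(x,r)$ is the subunit ball. This determines $N(\lambda)$ only up to constant factors.

The exact asymptotic formulas known in the singular case require further structure. Menikoff and Sj\"ostrand \cite{MS} treat symplectic characteristic manifolds. Chen and Chen \cite{CC} treat smooth non-characteristic domains in which the set $H$ of points of maximal homogeneous dimension has positive measure. Colin de Verdi\`ere, Hillairet and Tr\'elat \cite{CHT} treat closed manifolds whose structure is real analytic, or is nilpotentizable along a stratified singular set. They also exhibit unusual asymptotics caused by flat coefficients.

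For homogeneous vector fields and domains containing the origin, Chen, Chen and Li \cite{CCL} proved \eqref{FP} and deduced $\lambda_k\approx k^{2/Q_0}(\ln k)^{-2d_0/Q_0}$ with $Q_0$ rational. Their paper raises two questions for general H\"ormander operators. \emph{How does $\lambda_k$ grow when $|H|=0$? Is \eqref{FP} valid for Dirichlet eigenvalues?} We answer both, and in the first we obtain an exact asymptotic formula with a power-saving remainder.

\emph{\textbf{Notations}}. We write $u\approx v$ if $C^{-1}v\le u\le Cv$ with $C$ independent of the variables under consideration, and we put $b=ns$.

Let $\mathfrak f$ be the free nilpotent Lie algebra of step $s$ with generators $e_1,\ldots,e_m$. Complete these to a basis $e_1,\ldots,e_p$ of iterated brackets, of lengths $d_1,\ldots,d_p$. This identifies $\mathfrak f$ with the Euclidean space $\R^p$. Let $F=\R^p$ be the corresponding group in exponential coordinates, with dilations $\delta_rz=(r^{d_i}z_i)_i$ and sub-Laplacian $L_F=-\sum_{j\le m}Z_j^2$, where $Z_j$ is the left-invariant field given by $e_j$. Let $Y_i$ be the commutator of $X_1,\ldots,X_m$ that corresponds to $e_i$. We put
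\[
V_z=\sum_{i=1}^pz_iY_i,\qquad K_x=\{z\in\R^p\mid V_z(x)=0\},\qquad \sigma(x,\xi)=(\langle\xi,Y_i(x)\rangle)_{1\le i\le p}.
\]
We use the Nagel--Stein--Wainger function in the form
\[
\Lambda(x,r)=\Big(\sum_{i_1<\cdots<i_n}|\det(Y_{i_1},\ldots,Y_{i_n})(x)|^2\,r^{2(d_{i_1}+\cdots+d_{i_n})}\Big)^{1/2},
\qquad J_E(r)=\int_E\frac{dx}{\Lambda(x,r)},
\]
with determinants taken relative to $dx$. The distance to the complement defines $\Omega_t=\{x\mid d(x,M\setminus\Omega)>t\}$, where $d$ is the subunit metric.

Fix an even Schwartz function $\eta\ge0$ with $\int\eta=1$ and $\operatorname{supp}\hat\eta\subset(-1,1)$. Fix also $\kappa\in(0,\kappa_0]$, where $\kappa_0=\kappa_0(n,m,s)>0$ is given in Proposition \ref{prop-main}. For $\lambda\ge1$ we always write
\begin{equation}\label{param}
r=\lambda^{-1/2},\quad T=\lambda^\kappa,\quad\rho=Tr,\quad\varphi=\mathbf 1_{[-T,T]}*\eta,\quad\varphi_\lambda(\tau)=\varphi(\rho\tau).
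\end{equation}
Thus $\varphi_\lambda$ is a slightly smoothed indicator function of $\{\tau^2\le\lambda\}$.

We call $\Omega$ \emph{non-characteristic} if $\Omega=\{f>0\}$ with $f\in C^\infty(M)$ and $Xf\ne0$ on $\{f=0\}$. We normalize $f$ so that $|Xf|=1$ on $\{f=0\}$. The choice $f\equiv1$ gives $\Omega=M$. For $x\in\Omega$, let $L_{F_x}$ be the Dirichlet realization of $L_F$ on
\[
F_x=\Big\{z\in F\Bigm|f(x)+\sum_{j\le m}z_jX_jf(x)>0\Big\},
\]
which is a half-space or all of $F$. Let $k_{\lambda,x}(z)$ be the kernel of $\varphi_\lambda(\sqrt{L_{F_x}})$ at $(0,z)$, extended by zero outside $F_x$. The main term of our law is
\begin{equation}\label{main-term}
\cN(\lambda)=\int_\Omega w_\lambda(x)\,dx,\qquad w_\lambda(x)=\frac1{\Lambda(x,1)}\int_{K_x}k_{\lambda,x}(z)\,dz,
\end{equation}
where $K_x$ carries its Euclidean measure. Put $\cN^{-1}(k)=\inf\{\lambda\ge1\mid\cN(\lambda)\ge k\}$.

\begin{theorem}\label{thm1}
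Let $X$ satisfy {\rm(H)}, and let $\Omega$ be non-characteristic or equal to $M$. Then for large $\lambda$,
\begin{equation}\label{sandwich}
N((1-\eps)\lambda)\le\cN(\lambda)\le N((1+\eps)\lambda)
\end{equation}
with $\eps=C\lambda^{-\kappa/b}$. Consequently,
\begin{equation}\label{weyl}
\lambda_k=\cN^{-1}(k)\big(1+O(k^{-2\kappa/b^2})\big)\qquad\text{as }k\to+\infty.
\end{equation}
Moreover, $N(\lambda)=\cN(\lambda)(1+O(\lambda^{-\kappa/(2b)}))$ outside a set of finite logarithmic measure.
\end{theorem}

If $F_x$ is replaced by $F$, the kernel no longer depends on $x$. Let $\Theta_\lambda$ be its Euclidean Fourier transform on $\R^p$. By Fourier inversion, \eqref{main-term} then becomes the phase space integral
\begin{equation}\label{phase}
\cN_0(\lambda)=\frac1{(2\pi)^n}\int_{T^*\Omega}\Theta_\lambda(\sigma(x,\xi))\,dx\,d\xi.
\end{equation}
This is the main term on closed manifolds. It is also the main term on most open sets, with no condition on the boundary.

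\begin{theorem}\label{thm2}
Let $X$ satisfy {\rm(H)}. For any non-empty open set $\Omega\subset M$, put $\omega(\lambda)=J_{\Omega\setminus\Omega_\rho}(r)/J_\Omega(r)$.
\begin{enumerate}
\item[(1)] There are $C$ and $\lambda_0$, independent of $\Omega$, such that \eqref{sandwich} holds for $\cN_0$ whenever $\lambda\ge\lambda_0$ and $\eps:=C(\lambda^{-\kappa}+\omega(\lambda))^{1/b}\le\frac12$.
\item[(2)] Let $\psi$ be a Lipschitz function on $M$. For almost every $t>\min\psi$, the set $\Omega=\{\psi<t\}$ satisfies $\omega(\lambda)=O(\lambda^{-\kappa})$. For these $t$, all conclusions of Theorem \ref{thm1} hold with $\cN_0$ in place of $\cN$.
\end{enumerate}
\end{theorem}

The next theorem answers the second question.

\begin{theorem}\label{thm3}
Let $X$ satisfy {\rm(H)}. For every open set $\Omega$ and all large $\lambda$,
\begin{equation}\label{FP-general}
C^{-1}J_{\Omega_{Cr}}(r)\le N(\lambda)\le CJ_\Omega(r),
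\end{equation}
uniformly in $\Omega$. Furthermore:
\begin{enumerate}
\item[(1)] The estimate \eqref{FP} holds on every non-characteristic domain.
\item[(2)] If $\psi$ is Lipschitz, then \eqref{FP} holds on $\{\psi<t\}$ for all $t>\min\psi$ outside a set of Hausdorff dimension zero.
\item[(3)] The estimate \eqref{FP} fails for a pair of polynomial H\"ormander vector fields on a disc in $\R^2$.
\end{enumerate}
\end{theorem}

Our last result shows that the main term cannot be replaced by a power of $\lambda$, even up to a factor $\lambda^{o(1)}$.

\begin{theorem}\label{thm4}
Let $\frac72<\alpha\le\beta<4$. Let $\Phi$ be a positive continuous function on $[1,+\infty)$ with $C^{-1}t^\alpha\le\Phi(t\lambda)/\Phi(\lambda)\le Ct^\beta$ for all $t,\lambda\ge1$. Then there is a smooth H\"ormander operator on $\R^7$, of step $5$ and elliptic outside a line, such that $N(\lambda)\approx\Phi(\lambda)$ as $\lambda\to+\infty$ on every bounded open set containing the origin.
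\end{theorem}

\begin{remark}
For $s=1$ we have $\Theta_\lambda(\sigma)=\varphi_\lambda(|\sigma|)$, so \eqref{phase} is the smoothed form of Weyl's phase space volume. In general, the symbols of the commutators enter along with those of the $X_j$, while $\Theta_\lambda$ is the same for all systems with given $m$ and $s$.
\end{remark}

\begin{remark}
We have not optimized the exponents. The formula \eqref{weyl} holds for all large $k$, but we do not know whether the exceptional set in the formula for $N(\lambda)$ can be removed. Theorems \ref{thm1} and \ref{thm2} do not give an exact law on every domain with characteristic points.
\end{remark}

\begin{remark}
Lifting to a free nilpotent group is due to Rothschild and Stein \cite{RS}; Lemma \ref{lem-lift} is a version of Goodman's construction \cite{Go}. Averages over the flows of the fields $V_{\delta_\rho z}$ are used in \cite{CNSW,AMY}. Limits of the spaces $\delta_\rho^{-1}K_x$ describe the tangent cones in \cite{AMY,Mo}, and bounds on periods in the manner of Yorke \cite{Yo} play a role there too. We use such a bound to compute the relevant fibre exactly, so the singular set never has to be described. The usual Tauberian step needs a regularly growing main term, which is not available here. We replace it by a lower bound on the number of eigenvalues in short intervals.
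\end{remark}

Section \ref{S2} collects estimates for subunit balls and for functions of $L_\Omega$. Section \ref{S3} describes the lifting. In Section \ref{S4} we compute the smoothed spectral function and count eigenvalues in short intervals. The theorems are proved in Section \ref{S5}, and Section \ref{S6} contains examples.

\section{Preliminaries}\label{S2}

\subsection{Subunit metric and volume estimates}

The distance $d(x,y)$ is the infimum of the times needed to join $x$ to $y$ by a curve with velocity $\sum_ja_jX_j$, where $\sum_ja_j^2\le1$. Nagel, Stein and Wainger \cite{NSW} proved that, for $0<t\le1$ and $z$ in a fixed bounded set,
\begin{equation}\label{NSW}
|B(x,t)|\approx\Lambda(x,t),\qquad d(x,e^{V_{\delta_tz}}x)\le Ct.
\end{equation}
From this and the definition of $\Lambda$,
\begin{equation}\label{doubling}
\Lambda(x,t)\le\Lambda(x,Rt)\le R^b\Lambda(x,t)\quad(R\ge1),\qquad\Lambda(y,t)\approx\Lambda(x,t)\quad\text{if }d(x,y)\le Ct.
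\end{equation}
In particular $J_{B(x,Ct)}(t)\approx1$. The function $(1-d(x,\cdot)/t)_+$ has $X$-gradient bounded by $1/t$, and it lies in $H^1_{X,0}(\Omega)$ when $x\in\Omega_t$ (see \cite{GN}). Let $P(t)$ be the largest cardinality of a $2t$-separated subset of $\Omega_t$.

\begin{lemma}\label{lem-pack}
For $0<t\le1$ we have $P(t)\ge cJ_{\Omega_t}(t)$, with $c$ independent of $\Omega$. If $\Omega$ is non-characteristic, then for $0<t\le r$ with $r$ small,
\begin{equation}\label{layer}
P(t)\ge cJ_\Omega(t),\qquad J_{\{0<f<t\}}(r)\le C\frac tr\,J_\Omega(r).
\end{equation}
\end{lemma}

\begin{proof}
The balls of radius $2t$ about a maximal $2t$-separated subset of $\Omega_t$ cover $\Omega_t$. This gives the first bound.

Near $\partial\Omega$, the flow $\Psi_\tau$ of $|Xf|^{-2}\sum_j(X_jf)X_j$ increases $f$ by $\tau$, moves points a distance at most $C\tau$, and has Jacobian $\approx1$. Since $f$ is Lipschitz, every point of $\Omega$ is therefore within distance $C't$ of $\Omega_t$. A maximal $(2C'+2)t$-separated subset of $\Omega$ has at least $cJ_\Omega(t)$ points. Moving them into $\Omega_t$ proves the second bound.

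Finally, the sets $\Psi_{jt}(\{0<f<t\})$, $0\le j\le r/t$, are disjoint subsets of $\Omega$. By \eqref{doubling}, the integral of $\Lambda(\cdot,r)^{-1}$ over each of them is comparable to $J_{\{0<f<t\}}(r)$.
\end{proof}

\subsection{Heat kernels and the wave equation}

Let $h$ and $h_\Omega$ be the heat kernels of $L$ and $L_\Omega$, so that $0\le h_\Omega\le h$. Jerison and S\'anchez-Calle \cite{JS} proved that
\begin{equation}\label{gauss}
h(y,y',t)+\sqrt t\,|X_yh(y,y',t)|\le\frac C{\Lambda(y,\sqrt t)}e^{-d(y,y')^2/(Ct)}\qquad(0<t\le1).
\end{equation}
The kernel of $\cos(t\sqrt{L_\Omega})$ is supported in $\{d\le|t|\}$; see \cite{Mel,Si}. By uniqueness for the wave equation, if $\phi$ is bounded and even with $\operatorname{supp}\hat\phi\subset[-1,1]$, then
\begin{equation}\label{fps}
\phi(t\sqrt{L_\Omega})u=\phi(t\sqrt L)u\quad\text{on }\Omega_t,\qquad u\in L^2(\Omega).
\end{equation}
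The same two facts hold on $F$.

\begin{lemma}\label{lem-sob}
For $0<t\le1$ and $u\in\operatorname{dom}(L_\Omega^b)$, put $\|u\|_t=\|(1+t^2L_\Omega)^bu\|_2$. Then:
\begin{enumerate}
\item[(a)] $|u(y)|\le C\Lambda(y,t)^{-1/2}\|u\|_t$ for $y\in\Omega$;
\item[(b)] $t|Xu(y)|\le C\Lambda(y,t)^{-1/2}\|u\|_t$ for $y\in\Omega_t$;
\item[(c)] $|u(y)|\le C(f(y)/t)^{1/2}\Lambda(y,t)^{-1/2}\|u\|_t$ for $y\in\Omega$, if $\Omega$ is non-characteristic and $t$ is small.
\end{enumerate}
The constants in {\rm(a)} and {\rm(b)} do not depend on $\Omega$.
\end{lemma}

\begin{proof}
We use the identity
\begin{equation}\label{subord}
(1+t^2L_\Omega)^{-b}=\frac1{\Gamma(b)}\int_0^\infty\tau^{b-1}e^{-\tau}e^{-\tau t^2L_\Omega}\,d\tau.
\end{equation}
For $\tau\le1$, \eqref{gauss} and \eqref{doubling} give
\[
\|h_\Omega(y,\cdot,\tau t^2)\|_2+t\sqrt\tau\,\|X_yh(y,\cdot,\tau t^2)\|_2\le C\tau^{-b/4}\Lambda(y,t)^{-1/2}.
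\]
Both norms are non-increasing in $\tau$. This proves (a), and also (b) when $\Omega=M$.

For general $\Omega$, multiply the Fourier transform of $(1+\tau^2)^{-b}$ by an even function in $C_0^\infty(-1,1)$ that equals $1$ near $0$, and call the result $\hat\phi_1$. Then $\phi_1-(1+\tau^2)^{-b}$ is a Schwartz function, and so is $\phi_2=1-(1+\tau^2)^b\phi_1$. Both $\hat\phi_1$ and $\hat\phi_2$ are supported in $[-1,1]$, and $|\phi_i|\le C(1+\tau^2)^{-b}$. By \eqref{fps},
\[
u=\phi_1(t\sqrt L)(1+t^2L_\Omega)^bu+\phi_2(t\sqrt L)u\quad\text{on }\Omega_t.
\]
Thus (b) follows from the case $\Omega=M$.

For (c), let $\tau>0$ be small. The function $G=1-e^{-f/\sqrt\tau}$ is smooth on $\overline\Omega$ and vanishes on $\partial\Omega$. Since $|1-|Xf|^2|\le Cf$ on $\Omega$,
\[
(1+\tau L)G=1-e^{-f/\sqrt\tau}\big(1-|Xf|^2-\sqrt\tau\,Lf\big)\ge\tfrac12.
\]
The function $e^{-\tau L_\Omega}1$ is non-increasing in $\tau$, so
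\[
(1-e^{-1})\,e^{-\tau L_\Omega}1\le(1+\tau L_\Omega)^{-1}1\le2G\le2f/\sqrt\tau.
\]
Together with \eqref{gauss}, this gives $\|h_\Omega(y,\cdot,\tau)\|_2^2\le Cf(y)\tau^{-1/2}\Lambda(y,\sqrt\tau)^{-1}$. Now (c) follows from \eqref{subord} as before.
\end{proof}

Let $u_j$ be orthonormal eigenfunctions of $L_\Omega$. By duality, (a) says that
\begin{equation}\label{resolvent}
\|(1+t^2L_\Omega)^{-b}(y,\cdot)\|_2^2=\sum_j(1+t^2\lambda_j)^{-2b}|u_j(y)|^2\le\frac C{\Lambda(y,t)}.
\end{equation}
Since $0\le\varphi_\lambda(\tau)\le C(1+r^2\tau^2)^{-2b}$, we obtain, uniformly in $\Omega$,
\begin{equation}\label{crude}
N(\lambda)\le CJ_\Omega(r)\le C\lambda^{b/2},\qquad0\le\varphi_\lambda(\sqrt{L_\Omega})(y,y)\le\frac C{\Lambda(y,r)}.
\end{equation}

\subsection{Subelliptic estimates on half-spaces}

Fix an open Euclidean ball $\cB\subset F$ containing the closed subunit ball of radius $2$ about $0$. Let $F_+$ be either $F$ or a half-space $\{a+\sum_{j\le m}c_jz_j>0\}$ with $|c|=1$ and $a$ bounded. Let $L_+$ be the Dirichlet realization of $L_F$ on $F_+$.

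The boundary of $F_+$ is non-characteristic. The local estimates up to the boundary of Kohn--Nirenberg \cite{KN} and Derridj \cite{De} therefore show that for each $j$ there is $j'$ with
\begin{equation}\label{half}
\|U\|_{C^j(\cB\cap\overline{F_+})}\le C\|(1+L_+)^{j'}U\|_2,\qquad U\in\operatorname{dom}(L_+^{j'}),
\end{equation}
and that $U=0$ on $\partial F_+$. The constants are uniform in $a$ and $c$. Indeed, these half-spaces are the images of $\{z_1>0\}$ under a compact family of left translations and automorphisms induced by $O(m)$, all of which preserve $L_F$.

\section{Lifting to the free nilpotent group}\label{S3}

Fix $x\in M$ and a small $\rho>0$. All constants in this section are independent of both. Define
\[
\pi(z)=e^{V_{\delta_\rho z}}x\quad(z\in\cB),\qquad A_yw=V_{\delta_\rho w}(y)\quad(y\in M,\ w\in\R^p).
\]
By the Cauchy--Binet formula, the linear surjection $A_y$ has Jacobian $\Lambda(y,\rho)$. We write $\Lambda=\Lambda(x,\rho)$ and $K=\ker A_x=\delta_\rho^{-1}K_x$. By \eqref{NSW} and \eqref{doubling}, $\Lambda(y,\rho)\approx\Lambda$ on $\pi(\cB)$.

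\begin{lemma}\label{lem-lift}
There is a second order differential operator $D$ on $\cB$, with coefficients uniformly bounded in every $C^j$, such that
\[
(\rho^2Lu)\circ\pi=(L_F+\rho D)(u\circ\pi),\qquad u\in C^\infty(M).
\]
\end{lemma}

\begin{proof}
Put $V=V_{\delta_\rho z}$. Variation of constants gives
\begin{equation}\label{dpi}
d\pi_z(w)=\int_0^1\big((e^{tV})_*V_{\delta_\rho w}\big)(\pi(z))\,dt.
\end{equation}
Expand $(e^{tV})_*$ by Taylor's formula to order $s$, using $\frac d{dt}(e^{tV})_*Y=-(e^{tV})_*[V,Y]$. Commutators of total length at most $s$ obey the relations of $\mathfrak f$. All other terms, and the Taylor remainder, carry the factor $\rho^{s+1}$. Hence
\[
d\pi_z(w)=A_{\pi(z)}E_zw+\rho^{s+1}R(\pi(z)),\qquad E_z=\frac{1-e^{-\operatorname{ad}z}}{\operatorname{ad}z}.
\]
Here $R$ is a vector field on $M$, linear in $w$ and smooth in $(z,\rho)$ up to $\rho=0$. By (H), $R=\sum_ic_iY_i$ with coefficients $c_i$ having the same properties. Since $d_i\le s$, we get
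\[
d\pi_z=A_{\pi(z)}(E_z+\rho S(z)),\qquad(S(z)w)_i=\rho^{s-d_i}c_i(\pi(z)),
\]
and $S$ is bounded in every $C^j(\cB)$.

In exponential coordinates $Z_j(z)=E_z^{-1}e_j$. Thus $\widetilde X_j=(E_z+\rho S(z))^{-1}e_j$ satisfies $d\pi(\widetilde X_j)=\rho X_j$, and $\widetilde X_j=Z_j+O(\rho)$ in every $C^j$. The operator $-\sum_j(\widetilde X_j^2+\rho(\operatorname{div}X_j\circ\pi)\widetilde X_j)$ has the required form.
\end{proof}

For $k\in C_0^\infty(\cB)$, define $\pi_*k$ by $\int_M(\pi_*k)u\,dx=\int_\cB k\,(u\circ\pi)\,dz$. Lemma \ref{lem-lift} gives
\begin{equation}\label{intertwine}
\rho^2L\,\pi_*k=\pi_*\big((L_F+\rho D^t)k\big),
\end{equation}
where $D^t$ is the transpose of $D$.

\begin{lemma}\label{lem-push}
The function $\pi_*k$ is smooth, and
\begin{gather}
\|(1+\rho^2L)^j\pi_*k\|_2\le C_j\Lambda^{-1/2}\|k\|_{C^{2j+2b}},\label{push1}\\
\pi_*k(x)=\frac1\Lambda\Big(\int_Kk\,dz+O(\rho\|k\|_\infty)\Big).\label{push2}
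\end{gather}
\end{lemma}

\begin{proof}
By \eqref{intertwine}, $(1+\rho^2L)^{j+b}\pi_*k$ is a measure on $\pi(\cB)$ of total variation at most $C_j\|k\|_{C^{2j+2b}}$. Applying $(1+\rho^2L)^{-b}$ and using \eqref{resolvent} gives \eqref{push1}. Smoothness follows by subellipticity.

We claim that $\pi^{-1}(x)=K\cap\cB$. If $z\in K$, then $V=V_{\delta_\rho z}$ vanishes at $x$, so $\pi(z)=x$. Conversely, suppose that $y(t)=e^{tV}x$ satisfies $y(1)=y(0)$. In a chart about $x$, the field $V$ has $C^1$ norm $O(\rho)$. Hence $|\dot y(t)-\dot y(t')|\le C\rho\sup|\dot y|$ on $[0,1]$. As $\int_0^1\dot y\,dt=0$, this gives $\sup|\dot y|\le C\rho\sup|\dot y|$. For small $\rho$ we conclude that $V(x)=0$, which proves the claim.

For $z\in K\cap\cB$, formula \eqref{dpi} reads $d\pi_z=\big(\int_0^1d(e^{tV})_x\,dt\big)A_x$. The first factor is $\mathrm{Id}+O(\rho)$. So $\pi$ is a submersion along the fibre, with Jacobian $(1+O(\rho))\Lambda$. The coarea formula yields \eqref{push2}.
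\end{proof}

\section{Asymptotic behaviour of the spectral function}\label{S4}

\subsection{The smoothed spectral function}

From now on the parameters are those of \eqref{param}.

\begin{proposition}\label{prop-main}
There is $A=A(n,m,s)\ge1$ such that the following holds with $\kappa_0=1/(32A(A^2+3A+1))$. Let $\Omega$ be non-characteristic or equal to $M$, and let $\lambda$ be large. Then $|w_\lambda(x)|\le CT^A/\Lambda(x,r)$ on $\Omega$, and
\begin{equation}\label{pointwise}
\big|\varphi_\lambda(\sqrt{L_\Omega})(x,x)-w_\lambda(x)\big|\le\frac C{T\Lambda(x,r)}\qquad\text{if }f(x)\ge T^{-A-1}r.
\end{equation}
\end{proposition}

\begin{proof}
We use the notation of Section \ref{S3}. Below, $A$ is any number that dominates the finitely many exponents produced by \eqref{half} and Lemmas \ref{lem-sob} and \ref{lem-push}. These depend only on $n,m,s$.

\emph{Step 1: rescaling.} Put
\[
\ell(z)=\frac{f(x)}\rho+\sum_{j\le m}z_jX_jf(x),\qquad F_+=\{\ell>0\}=\delta_\rho^{-1}F_x.
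\]
By Taylor's formula,
\begin{equation}\label{taylor}
\rho^{-1}f\circ\pi=\ell+O(\rho)\quad\text{on }\cB.
\end{equation}
If $\ell\ge1$ on $\cB$, finite propagation speed lets us replace $F_+$ by $F$, and the cut-off functions below are taken equal to $1$. Otherwise $f(x)\le C\rho$ and $|Xf(x)|\ge\frac12$. In both cases \eqref{half} holds uniformly.

Let $k=\varphi(\sqrt{L_+})(0,\cdot)$, which is supported in the unit subunit ball. By homogeneity, $k_{\lambda,x}\,dz$ is the image of $k\,dz$ under $\delta_\rho$. Also, $w_\lambda(x)$ is the density at $0$ of the image of $k_{\lambda,x}\,dz$ under $z\mapsto V_z(x)$. Therefore
\begin{equation}\label{w}
w_\lambda(x)=\frac1\Lambda\int_Kk\,dz.
\end{equation}
We have $\sup_\tau(1+\tau^2)^j\varphi(\tau)\le C_jT^{2j}$. So \eqref{half} and its dual form give
\begin{equation}\label{model}
\|\varphi(\sqrt{L_+})(z',\cdot)\|_{C^{4b}(\cB\cap\overline{F_+})}\le CT^A,\qquad z'\in\cB\cap F_+.
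\end{equation}
Since $\Lambda\ge\Lambda(x,r)$, this proves the bound on $w_\lambda$.

\emph{Step 2: transfer of waves.} Put $\theta=T^{-A-2}$ and $\gamma=\rho^{1/(8A)}$, and assume $f(x)\ge\theta\rho$. By the choice of $\kappa_0$, we have $\rho\le\gamma=o(\theta)$ and
\begin{equation}\label{choice}
\gamma(T/\theta)^A\le T^{-1},\qquad T\rho^{1/2}\gamma^{-2A}\le T^{-1}.
\end{equation}
Let $k_0\ge0$ be a fixed bump function dilated to the subunit ball of radius $\gamma$ about $0$, with $\int k_0=1$. Put $k_t=\cos(t\sqrt{L_+})k_0$ for $|t|\le1$. Then $k_t$ is smooth up to $\partial F_+$, vanishes there, and has support in a fixed compact subset of $\cB$. By \eqref{half},
\[
\|k_t\|_{C^2(\overline{F_+})}\le C\gamma^{-A}.
\]

Choose a smooth function $\zeta_0$ equal to $0$ on $(-\infty,1]$ and to $1$ on $[2,+\infty)$. Put $\zeta=\zeta_0(\ell/(C_1\rho))$, with $C_1$ so large that $\pi$ maps $\cB\cap\operatorname{supp}\zeta$ into $\Omega$; this is possible by \eqref{taylor}. Then $v_t=\pi_*(\zeta k_t)$ belongs to $C_0^\infty(\Omega)$. The function $v_0=\pi_*k_0$ is a probability density supported in $B(x,C\gamma\rho)$, and \eqref{push1} gives $\|v_0\|_\rho\le C\Lambda^{-1/2}\gamma^{-A}$. By \eqref{intertwine},
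\[
(\partial_t^2+\rho^2L_\Omega)v_t=\pi_*g_t,\qquad g_t=[L_F,\zeta]k_t+\rho D^t(\zeta k_t).
\]

The strip $\{0<\ell<2C_1\rho\}\cap\cB$ has measure $O(\rho)$. On it $|k_t|\le C\rho\gamma^{-A}$, and hence $|g_t|\le C\rho^{-1}\gamma^{-A}$. Outside the strip, $|g_t|\le C\rho\gamma^{-A}$. Apply Lemma \ref{lem-sob}(c) on the strip, where $f\circ\pi\le C\rho^2$, and Lemma \ref{lem-sob}(a) outside it. We obtain
\[
|\langle\pi_*g_t,u\rangle|=\Big|\int g_t\,(u\circ\pi)\,dz\Big|\le C\rho^{1/2}\gamma^{-A}\Lambda^{-1/2}\|u\|_\rho,\qquad u\in\operatorname{dom}(L_\Omega^b).
\]
Since $\partial_tv_t=0$ at $t=0$, Duhamel's formula gives
\[
\langle v_t-\cos(t\rho\sqrt{L_\Omega})v_0,v_0\rangle=\int_0^t\Big\langle\pi_*g_{t'},\frac{\sin((t-t')\rho\sqrt{L_\Omega})}{\rho\sqrt{L_\Omega}}v_0\Big\rangle dt'=O(\rho^{1/2}\gamma^{-2A}\Lambda^{-1}).
\]
Integrate against $\hat\varphi(t)/2\pi$, which is supported in $[-1,1]$ and has $L^1$ norm $O(T)$. With $k'=\varphi(\sqrt{L_+})k_0$, we find from \eqref{choice} that
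\begin{equation}\label{transfer}
\langle\varphi(\rho\sqrt{L_\Omega})v_0,v_0\rangle=\langle\pi_*(\zeta k'),v_0\rangle+O(T^{-1}\Lambda^{-1}).
\end{equation}

\emph{Step 3: passing to the diagonal.} Let $\mathcal E(y,y')$ be the kernel of $\varphi(\rho\sqrt{L_\Omega})$. For small $c$ we have $B(x,c\theta\rho)\subset\Omega_{c\theta\rho}$. For $y'$ in this ball, \eqref{resolvent} gives $\|\mathcal E(\cdot,y')\|_\rho\le CT^{4b}\Lambda^{-1/2}$. Lemma \ref{lem-sob}(b) with $t=c\theta\rho$ then shows that $\rho|X_y\mathcal E(y,y')|\le C(T/\theta)^A\Lambda^{-1}$ on the ball. The kernel is symmetric. So the left side of \eqref{transfer} equals
\[
\mathcal E(x,x)+O(\gamma(T/\theta)^A\Lambda^{-1}).
\]

For the right side, put $\zeta_1=\zeta_0(4\ell/\theta)$ and $v=\pi_*(\zeta_1k')$. By \eqref{taylor}, $\pi_*(\zeta k')-v$ is supported in $\{f<\frac34\theta\rho\}$, which is disjoint from $\operatorname{supp}v_0$. By \eqref{model}, $\|\zeta_1k'\|_{C^{4b}}\le C(T/\theta)^A$. Hence \eqref{push1} and Lemma \ref{lem-sob}(b), applied on $M$, give $\rho|Xv|\le C(T/\theta)^A\Lambda^{-1}$ on $B(x,\rho)$. It follows that
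\[
\langle\pi_*(\zeta k'),v_0\rangle=v(x)+O(\gamma(T/\theta)^A\Lambda^{-1}).
\]
On $K\cap\cB$ we have $\pi=x$, so $\zeta_1=1$ there by \eqref{taylor}. Moreover, \eqref{model} and the symmetry of the kernel give $|k'-k|\le C\gamma T^A$. By \eqref{push2} and \eqref{w},
\[
v(x)=w_\lambda(x)+O(\gamma T^A\Lambda^{-1}).
\]
These estimates, with \eqref{transfer} and \eqref{choice}, prove \eqref{pointwise}.
\end{proof}

\subsection{Eigenvalues in short intervals}

\begin{proposition}\label{prop-gap}
There is $C_2\ge1$, independent of the open set $\Omega$, with the following property. Suppose that $0<\eps\le1$ and $\sqrt\mu\ge(C_2/\eps)^2$. Then $L_\Omega$ has at least $P(C_2\eps^{-1}\mu^{-1/2})$ eigenvalues in $((1-\eps)\mu,(1+\eps)\mu)$.
\end{proposition}

\begin{proof}
Put $R=C_2/\eps$ and $t=R\mu^{-1/2}$, so that $t\le1/R$. By (H), the $X_j$ have no common zero. Hence for each $y\in M$ there is a real function $g\in C^\infty(M)$ with $|Xg(y)|=1$ and with $C^2$ norm bounded independently of $y$. For $y\in\Omega_t$, let
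\[
u=\chi e^{i\sqrt\mu g},\qquad\chi=(1-d(y,\cdot)/t)_+.
\]
For $v\in H^1_{X,0}(\Omega)$, one integration by parts gives
\begin{multline*}
\langle Xu,Xv\rangle-\mu\langle u,v\rangle\\
=\int e^{i\sqrt\mu g}\Big(X\chi\cdot X\bar v+\big[i\sqrt\mu(\chi Lg-X\chi\cdot Xg)+\mu\chi(|Xg|^2-1)\big]\bar v\Big)dx.
\end{multline*}
On $B=B(y,t)$ we have $|X\chi|\le\sqrt\mu/R$ and $||Xg|^2-1|\le C/R$. Also $|B|\le C\|u\|_2^2$ by doubling. Thus
\[
|\langle Xu,Xv\rangle-\mu\langle u,v\rangle|\le\frac{C\sqrt\mu}R\|u\|_2\Big(\int_B|Xv|^2+\mu|v|^2\Big)^{1/2}.
\]
Let $y$ run over a $2t$-separated subset of $\Omega_t$ with $P(t)$ points. The balls are disjoint. By the Cauchy--Schwarz inequality, every $u$ in the span of these $P(t)$ functions satisfies
\[
\|(L_\Omega+\mu)^{-1/2}(L_\Omega-\mu)u\|_2\le\frac{C\sqrt\mu}R\|u\|_2.
\]
If the interval contained fewer than $P(t)$ eigenvalues, some $u\ne0$ in the span would be orthogonal to all the corresponding eigenfunctions. The left side would then be at least $\frac12\eps\sqrt\mu\|u\|_2$. This is impossible once $C_2>2C$.
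\end{proof}

\section{Proofs of main results}\label{S5}

\subsection{Proof of Theorem \ref{thm1}}

Write $J=J_\Omega(r)$. Integrate \eqref{pointwise} over $\{f\ge T^{-A-1}r\}$. On the rest of $\Omega$ use \eqref{crude}, the bound on $w_\lambda$, and \eqref{layer}. This gives
\begin{equation}\label{trace}
\Big|\sum_j\varphi_\lambda(\sqrt{\lambda_j})-\cN(\lambda)\Big|\le C\vartheta J,\qquad\vartheta=T^{-1}.
\end{equation}
Put $\eps=C_0\vartheta^{1/b}$, with $C_0\ge1$ to be chosen, and suppose $\eps\le\frac12$. Since $b\ge2$, we have $T\eps\ge T^{1/2}$. For $|r^2\tau^2-1|\ge\eps/2$, the rapid decay of $\eta$ gives
\[
|\varphi_\lambda(\tau)-\mathbf 1_{\{\tau^2\le\lambda\}}|\le C(T\eps)^{-4b}(1+r^2\tau^2)^{-2b}\le CT^{-1}(1+r^2\tau^2)^{-2b}.
\]
Using $0\le\varphi_\lambda\le1$, \eqref{resolvent} and \eqref{trace}, we obtain
\begin{equation}\label{almost}
N((1-\tfrac\eps2)\lambda)-C\vartheta J\le\cN(\lambda)\le N((1+\tfrac\eps2)\lambda)+C\vartheta J,
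\end{equation}
with $C$ independent of $C_0$.

Now apply Proposition \ref{prop-gap} with $\mu=(1\pm\frac34\eps)\lambda$ and with $\eps/8$ in place of $\eps$. Its hypothesis holds for large $\lambda$, because $\eps^{-2}\le\lambda^\kappa$. Each of the intervals
\[
((1-\eps)\lambda,(1-\tfrac\eps2)\lambda),\qquad((1+\tfrac\eps2)\lambda,(1+\eps)\lambda)
\]
therefore contains at least $P(t)$ eigenvalues, for some $t\approx r/\eps$. By \eqref{layer} and \eqref{doubling},
\begin{equation}\label{absorb}
P(t)\ge c\eps^bJ=cC_0^b\vartheta J.
\end{equation}
For large $C_0$ this absorbs the errors in \eqref{almost}, and \eqref{sandwich} follows.

By \eqref{sandwich}, for large $\lambda$ we have $\cN(\lambda)\ge k$ if $(1-\eps)\lambda\ge\lambda_k$, and $\cN(\lambda)<k$ if $(1+\eps)\lambda<\lambda_k$. Since $\cN$ is bounded on bounded intervals, $\cN^{-1}(k)=\lambda_k(1+O(\lambda_k^{-\kappa/b}))$. As $\lambda_k\ge ck^{2/b}$ for large $k$ by \eqref{crude}, this proves \eqref{weyl}.

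For the last assertion, put $G(t)=\ln N(e^t)$ and $\eps_j=Ce^{-j\kappa/b}$ with $C$ large. For large $t$, the function $G$ is non-decreasing and $0\le G(t)\le Ct$. Hence
\[
\int_j^{j+1}\big(G(t+\eps_j)-G(t-\eps_j)\big)\,dt\le Cj\eps_j.
\]
The integrand exceeds $\sqrt{\eps_j}$ only on a set of measure at most $Cj\sqrt{\eps_j}$, and these measures are summable. For all other $t\in[j,j+1]$, \eqref{sandwich} gives $|\ln\cN(e^t)-G(t)|\le\sqrt{\eps_j}$. \qed

\subsection{Proof of Theorem \ref{thm2}}

(1) Let $w^0_\lambda$ be the function $w_\lambda$ of the closed manifold $M$, so that $\cN_0(\lambda)=\int_\Omega w^0_\lambda\,dx$. On $\Omega_\rho$, \eqref{fps} and Proposition \ref{prop-main} for $M$ give
\[
|\varphi_\lambda(\sqrt{L_\Omega})(x,x)-w^0_\lambda(x)|\le CT^{-1}\Lambda(x,r)^{-1}.
\]
On $\Omega\setminus\Omega_\rho$, both terms are $O(\Lambda(x,r)^{-1})$, by \eqref{crude} and the same proposition. Hence \eqref{trace} holds for $\cN_0$ with $\vartheta=T^{-1}+\omega(\lambda)$.

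Put $\eps=C_0\vartheta^{1/b}$. If $\eps\le\frac12$, then $\omega(\lambda)\le\frac12$. The radius $t\approx r/\eps$ used above is at most $\rho$ for large $\lambda$. So Lemma \ref{lem-pack} gives
\[
P(t)\ge cJ_{\Omega_\rho}(t)\ge c\eps^bJ_{\Omega_\rho}(r)\ge\tfrac c2\eps^bJ.
\]
This is \eqref{absorb}, and the previous proof applies. No constant depends on $\Omega$.

(2) We may assume that $\psi$ is $1$-Lipschitz for $d$. Write $\Omega^t=\{\psi<t\}$, so that $\Omega^{t-a}\subset(\Omega^t)_a$ for $a>0$. Fix $t_0>\min\psi$ and let $r=2^{-j}$. The function $G_j(t)=\ln J_{\Omega^t}(r)$ is non-decreasing on $[t_0,+\infty)$, with total increase at most $Cj$. For $a,\tau>0$, put
\[
E_j(a,\tau)=\{t\ge t_0+a\mid G_j(t)-G_j(t-a)>\tau\}.
\]
An $a$-separated subset of this set has at most $Cj/\tau$ points. Therefore
\begin{equation}\label{cover}
E_j(a,\tau)\text{ is covered by at most }Cj/\tau\text{ intervals of length }2a.
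\end{equation}
Take $a=\rho=r^{1-2\kappa}$ and $\tau=\rho^{1/2}$. The measures of these sets are summable in $j$, so almost every $t>t_0$ lies in only finitely many of them. For such $t$ we have $\omega(\lambda)\le\rho^{1/2}\le\lambda^{-\kappa}$ at $\lambda=4^j$, for all large $j$. By \eqref{doubling} and the monotonicity of $\rho$, it follows that $\omega(\lambda)=O(\lambda^{-\kappa})$ for all large $\lambda$. Since $t_0$ is arbitrary, (2) follows from (1). \qed

\subsection{Proof of Theorem \ref{thm3}}

The upper bound in \eqref{FP-general} is contained in \eqref{crude}. The functions $(1-d(y,\cdot)/t)_+$ attached to a $2t$-separated subset of $\Omega_t$ have disjoint supports up to null sets, and Rayleigh quotients at most $Ct^{-2}$. So the min-max principle gives $N(\lambda)\ge P(Cr)$. Lemma \ref{lem-pack} now yields the lower bound in \eqref{FP-general}, and together with \eqref{NSW} it yields (1).

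For (2), use \eqref{cover} with $a=C2^{-j}$ and $\tau=1$, where $C$ is the constant in \eqref{FP-general}. Since $\sum_jj2^{-j\delta}<\infty$ for every $\delta>0$, the set of $t$ lying in infinitely many $E_j$ has Hausdorff dimension zero. For any other $t>t_0$, the set $\Omega=\Omega^t$ satisfies $J_\Omega(r)\le eJ_{\Omega_{Cr}}(r)$ for all small dyadic $r$. By \eqref{doubling}, the same bound holds for all small $r$ with a larger constant. Then \eqref{FP-general} gives \eqref{FP}.

Part (3) is Example \ref{ex1} below. \qed

\subsection{Proof of Theorem \ref{thm4}}

Put $\ell(r)=r^7\Phi(r^{-2})$ for $0<r\le1$. Then
\begin{equation}\label{ell}
C^{-1}t^{2\alpha-7}\le\ell(r/t)/\ell(r)\le Ct^{2\beta-7}\quad(t\ge1),\qquad0<2\alpha-7\le2\beta-7<1.
\end{equation}
After mollifying in $\ln r$, which changes $\ell$ by a bounded factor, we may assume $|(r\partial_r)^j\ell|\le C_j\ell$ for small $r$.

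Use coordinates $(x,y,z)\in\R^5\times\R\times\R$. Put $w(y)=e^{-1/|y|}$. Let $a(y)=y^{-2}w\,\ell(w)$ for small $y\ne0$, with $a(0)=0$, and extend $a$ to be smooth and positive for $y\ne0$. By \eqref{ell}, for small $y$,
\[
cw\le a\le Cy^{-2}w^{8-2\beta},\qquad|a^{(j)}|\le C_j|y|^{-2j}a.
\]
So $a$ is smooth and flat at $0$. Define
\[
g=|x|^2-a(y),\qquad q=g^2+aw^2,\qquad X=(\partial_{x_1},\ldots,\partial_{x_5},\partial_y,q\partial_z).
\]
The function $q$ vanishes only on the line $x=y=0$, and $\partial_{x_1}^4q=24$. The non-zero commutators are the fields $\pm(\partial^\nu q)\partial_z$. Hence (H) holds with $s=5$, and
\[
\Lambda\approx r^7q_r,\qquad q_r=\sum_{|\nu|\le4}r^{|\nu|}|\partial^\nu q|.
\]

We claim that, for $y$ small and $x$ bounded,
\[
q_r\approx G:=g^2+aw^2+r^2|x|^2+r^4.
\]
The second radial derivative of $q$ in $x$ is $8|x|^2+4g$, and $r^2|g|\le g^2+r^4$. This gives $G\le Cq_r$. For the converse, note that $r^2a\le r^2|x|^2+r^2|g|\le CG$. All derivatives of $a$ and of $\sqrt a\,w$ are $O(\sqrt a)$. Hence $r^{|\nu|}|\partial^\nu u|\le C\sqrt G$ for $u=g$ and for $u=\sqrt a\,w$. Leibniz's rule gives $q_r\le CG$, which proves the claim.

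Fix $R_0>0$, and let $y\neq0$ be so small that $R=\sqrt a$ satisfies $2R\le R_0$. We estimate $\int_{|x|<R_0}dx/G$. Outside the shell $R/2\le|x|\le2R$ we have $G\ge c|x|^4$, so this region contributes $O(1)$. If $r>R$, the shell contributes at most $CR^5/r^4=O(1)$, and also $a/(w+r)=O(1)$. If $r\le R$, then on the shell
\[
G\approx R^2\big((|x|-R)^2+(w+r)^2\big),\qquad w+r\le CR,
\]
so the shell contributes $\approx a/(w+r)$. As $G$ is bounded, in all cases
\[
\int_{|x|<R_0}\frac{dx}G\approx1+\frac a{w+r}.
\]
For $y>0$ we have $a\,dy=\ell(w)\,dw$. Also, \eqref{ell} gives $\int_0^{w_0}\ell(w)(w+r)^{-1}dw\approx\ell(r)$ for fixed $w_0$ and small $r$. Away from $y=0$, the function $q$ is locally bounded below. Therefore
\[
J_E(r)\approx r^{-7}\ell(r)\approx\Phi(\lambda)
\]
for every bounded neighbourhood $E$ of the origin. The theorem now follows from \eqref{FP-general}. \qed

\section{Some examples}\label{S6}

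\begin{example}[Failure of the Fefferman--Phong estimate]\label{ex1}
On $\R^2$, let
\[
X_1=\partial_x,\qquad X_2=(x^6+y^2)\partial_y,\qquad\Omega=\{x^2+(y-1)^2<1\}.
\]
These fields satisfy (H) with $s=7$.

For small $r$, the disc contains the set $\{r^3<y<2r^3,\ |x|<\sqrt y\}$, which has area $\approx r^{9/2}$. Along a subunit curve of length $r$ starting in this set, $|x|\le2r$ and $|\dot y|\le Cr^6$. So the balls of radius $r$ centred there have area at most $Cr^8$. The integral in \eqref{FP} is therefore at least $cr^{-7/2}=c\lambda^{7/4}$.

On the other hand, the horizontal chord of $\Omega$ at height $y$ has length at most $2\sqrt{2y}$. Hence $\|X_1u\|_2^2\ge\int_\Omega y^{-1}|u|^2$ on $H^1_{X,0}(\Omega)$. Choose smooth functions $\chi_1,\chi_2$ of $y/r^2$ with $\chi_1^2+\chi_2^2=1$, supported in $\{y<r^2/2\}$ and $\{y>r^2/4\}$ respectively. On $\Omega$ we have $|X\chi_i|\le Cr^2$. The IMS localization formula gives
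\[
\|Xu\|_2^2\ge2\lambda\|\chi_1u\|_2^2+\|X(\chi_2u)\|_2^2-Cr^4\|u\|_2^2.
\]
By the min-max principle, for large $\lambda$ the number $N(\lambda)$ is at most the number of Dirichlet eigenvalues of $\Omega'=\Omega\cap\{y>r^2/4\}$ in $[0,2\lambda]$. Since $\Lambda\ge r^2y^2$, the bound \eqref{crude} yields
\[
N(\lambda)\le CJ_{\Omega'}(r)\le Cr^{-2}\int_{r^2/4}^2y^{-3/2}\,dy\le C\lambda^{3/2}.
\]
Thus the two sides of \eqref{FP} differ by a factor of at least $c\lambda^{1/4}$.
\end{example}

\begin{example}[Homogeneous operators]
Let $X$ be homogeneous of degree one for dilations $D_t$ of $\R^n$ with positive integer weights and homogeneous dimension $Q$, as in \cite{CCL}. Let $\Omega$ be a Euclidean ball centred at the origin; it may have characteristic points. From $\Lambda(D_tx,r)=t^Q\Lambda(x,r/t)$ we get
\[
J_{D_t\Omega}(r)=J_\Omega(r/t)\ge t^bJ_\Omega(r)\qquad(0<t\le1).
\]
Since $D_{1-C\rho}\Omega\subset\Omega_\rho$, it follows that $\omega(\lambda)\le C\rho$. By Theorem \ref{thm2}(1), the formula \eqref{weyl} holds with $\cN_0$ for every radius. On such balls this sharpens the two-sided estimate of \cite{CCL} to an asymptotic equality.
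\end{example}

\begin{example}[Irrational and oscillating exponents]
Take $\Phi(\lambda)=\lambda^{Q_0/2}$ in Theorem \ref{thm4}. This gives $\lambda_k\approx k^{2/Q_0}$ for any real $Q_0\in(7,8)$. So the rationality of $Q_0$ in \cite{CCL,CHT} does not extend to smooth vector fields. The function
\[
\Phi(\lambda)=\lambda^{\frac{15}4+\frac1{10}\sin\ln\ln(e^2\lambda)}
\]
is also admissible, because $\lambda\Phi'/\Phi$ stays in $[3.6,3.9]$. For the resulting operator, $\ln N(\lambda)/\ln\lambda$ has no limit. Nevertheless, Theorem \ref{thm2} determines $\lambda_k$ up to a relative error $O(k^{-\delta})$ on almost every ball centred at the origin.
\end{example}

\end{document}
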